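\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hfill Q.E.D.\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\mathrm{tr}}

\title{Noether normalization for rings of invariants:\\ polynomial time in every characteristic,\\ and a counterexample to the general conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mulmuley's problem NNL asks for a small set of homogeneous invariants, given by small circuits, over which a ring of invariants is integral. Its strong form also asks that the set separate closed orbits. We prove the following unconditionally, over an algebraically closed field of any characteristic.

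(1) The strong form of NNL can be solved in deterministic polynomial time for tuples of matrices under simultaneous conjugation, and for every quiver.

(2) The same holds for tuples of matrices under the left-right action.

(3) The same holds for the representations of any fixed connected reductive group.

(4) For cubic forms in $m$ variables, with $3\mid m$, every homogeneous system of parameters has an element of degree $2^{2^{\Omega(m)}}$. Every set of homogeneous invariants over which the invariant ring is integral needs circuits of total size $2^{\Omega(m)}$. The same holds for forms of any fixed degree, and tensors of any fixed order, at least three.

The last result disproves the conjecture that NNL is in P for all representations of reductive groups, even when no restriction is put on degrees.
\end{abstract}

\section{Introduction}

Let a reductive group $G$ act linearly on a space $V$. By Noether's Normalization Lemma, the invariant ring $K[V]^G$ is integral over a subring generated by at most $\dim V$ homogeneous invariants. The classical proof chooses these generically from a space of exponential dimension or more. Mulmuley \cite{M} asked whether polynomially many such invariants can be written down, as circuits, in deterministic polynomial time. He called this problem NNL.

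The unconditional deterministic algorithms of \cite{M} run in quasi-polynomial time in two cases. One is the ring of matrix invariants, outside a range of small characteristics. The other is the ring of invariants of a group of constant dimension, in characteristic zero. The ring of matrix semi-invariants is treated there under a derandomization hypothesis. It is conjectured in \cite[Section 9.6]{M} that polynomial time suffices for every representation of every reductive group.

In this article all three cases are solved in polynomial time in every characteristic, and the general conjecture is shown to be false. Parts of the positive results, mainly in characteristic zero, follow from work that appeared in 2026. We say which parts after each statement.

\medskip\noindent{\bf Notation:} $K$ is an algebraically closed field of arbitrary characteristic $p\ge0$. We write $v\sim v'$ if all invariants agree at $v$ and $v'$, or equivalently, if the closures of their orbits meet. The matrix units are $E_{ab}$. For a tuple $A$ of matrices and a word $\alpha=i_1\cdots i_l$, we put $A_\alpha=A_{i_1}\cdots A_{i_l}$.

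\subsection{The problem NNL}

We use the terminology of \cite[Definition 9.1]{M}. An {\em s.s.o.p.} (small system of parameters) is a set $S$ of polynomially many homogeneous invariants of polynomial degree, given by circuits of polynomial bit-length, such that $K[V]^G$ is integral over $K[S]$. In an s.s.o.p.\ {\em without degree restrictions}, the invariants are still homogeneous, but their degrees are arbitrary. An {\em e.s.o.p.} (explicit system of parameters) is an s.s.o.p.\ whose circuits can be computed in deterministic polynomial time. The set $S$ is {\em separating} if $v\sim v'$ whenever $s(v)=s(v')$ for all $s\in S$. NNL is the problem of constructing an s.s.o.p., and its {\em strong form} asks for a separating one.

All circuits constructed below are weakly skew, so they can be converted into symbolic determinants \cite{MP}. Their constants are rational if $p=0$. If $p>0$, they lie in an extension, of logarithmic degree, of the finite field over which the input is given. Running times then include a factor $\poly(\log p)$.

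\subsection{The ring of matrix invariants}

\begin{theorem}\label{tconj}
Let $G=SL_m(K)$ act on $V=M_m(K)^r$ by simultaneous conjugation. Then $K[V]^G$ has a separating e.s.o.p., computable in $\poly(m,r)$ time. The same holds for the invariant ring of any quiver, with the dimension vector given in unary.
\end{theorem}

Theorem 1.4 of \cite{M}, which incorporates work of Forbes and Shpilka \cite{FS}, gives quasi-polynomial time for $p\notin[2,\lfloor m/2\rfloor]$. Hitting sets of polynomial size for noncommutative branching programs have recently been found in characteristic zero \cite{OA1,BL,Lu} and in positive characteristic \cite{OA2}. Lu \cite{Lu} deduces a polynomial-size explicit separating family of traces over $\mathbb C$. Such hitting sets can also be used in the argument of \cite{M} in its range of characteristics.

The new content of Theorem~\ref{tconj} is thus the range $2\le p\le m/2$. In this range \cite[Theorem 10.1(b)]{M} assumes black-box derandomization of symbolic determinant identity testing. Derksen and Makam \cite{DM1} separate any two given inequivalent tuples in polynomial time in every characteristic, but their invariant depends on the tuples.

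By \cite[Sections 10.3 and 10.4]{M}, Theorem~\ref{tconj} yields, in every characteristic, explicit parametrizations of the closed orbits in $V$ and of the semisimple representations of any finitely generated algebra.

\subsection{The ring of matrix semi-invariants}

\begin{theorem}\label{tlr}
Let $G=SL_m(K)\times SL_m(K)$ act on $V=M_m(K)^r$ by $(g,h)\cdot(A_i)=(gA_ih^{-1})$. Then $K[V]^G$ has a separating e.s.o.p., computable in $\poly(m,r)$ time.
\end{theorem}

The remark closing \cite[Section 10.1]{M} obtains this for $p=0$ under the hypothesis just mentioned, and asks for an unconditional proof. The weaker task of cutting out the null cone amounts to black-box testing of noncommutative singularity. Section~\ref{stech} describes the recent work on that task.

\subsection{The general ring of invariants}

Fix a root datum. It determines a connected reductive group $G$, split over $\Z$, which we regard as a matrix group in a fixed way. A representation $V$ of dimension $n$ and {\em degree} $d$ is specified by its representation matrix. The entries of this matrix are polynomials of degree at most $d$ in the entries of $g\in G$, with coefficients in $\Q$ or in a finite field.

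\begin{theorem}\label{tfixed}
For fixed $G$, the ring $K[V]^G$ has a separating e.s.o.p., computable in time polynomial in $n$, $d$ and the bit-length of the specification.
\end{theorem}

For $G=SL_m$ and $p=0$, the specification used in \cite{M} can be converted to this one in polynomial time, with $d\le n$ \cite[Lemmas 8.3 and 8.4]{M}. The running time in \cite[Theorem 1.6]{M} is $n^{O(\log\log n)}$. For $p=0$, polynomial time also follows by combining \cite[Theorems 9.5 and 9.9]{M} with the hitting set of Bhardwaj et al.\ \cite{BL} for diagonal depth three circuits. That route uses the Reynolds operator and Derksen's degree bound \cite{Der}. Neither is available for $p>0$, which is the new case of Theorem~\ref{tfixed}.

\subsection{Failure of the general conjecture}

\begin{theorem}\label{tlower}
Fix $k\ge3$, and let $m$ range over the multiples of $k$. Let $V$ be the space of forms of degree $k$ in $m$ variables with $G=SL_m(K)$, or let $V=(K^m)^{\otimes k}$ with $G=SL_m(K)^k$. Let $S$ be a finite set of nonconstant homogeneous invariants such that $K[V]^G$ is integral over $K[S]$. Then
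\[ \sum_{s\in S}\log_2\deg s\ \ge\ 2^{\Omega(m)}. \]
In particular, circuits over $K$ for the elements of $S$ have total size $2^{\Omega(m)}$, and every homogeneous system of parameters has an element of degree $2^{2^{\Omega(m)}}$.
\end{theorem}

So these rings have no s.s.o.p., even without degree restrictions and even non-uniformly. This disproves the conjecture of \cite[Section 9.6]{M} that the strong form of NNL is always in P. Theorems~\ref{tlr} and \ref{tlower} together give a dichotomy in every characteristic: for tuples of tensors of fixed order $k\ge2$ under $SL_m^k$, NNL can be solved in polynomial time if and only if $k=2$.

Two kinds of negative results were known. Derksen and Makam \cite{DM2,DM3} proved exponential degree lower bounds for tuples of cubic forms and of tensors. Such bounds exclude an s.s.o.p.\ of polynomial degree. They do not exclude one without degree restrictions, since small circuits can have exponential degree. Garg et al.\ \cite{GI} showed, under complexity assumptions, that {\em generators} need not have a succinct encoding. They left open the corresponding question for separating invariants. Theorem~\ref{tlower} is unconditional and applies to every homogeneous set that cuts out the null cone.

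\subsection{Proof technique}\label{stech}

The algorithms start from an explicit matrix substitution that keeps every nonsingular noncommutative linear matrix invertible (Theorem~\ref{thit}). We claim no novelty for the method behind it. The folded Wronskian count comes from the subspace designs of Guruswami and Kopparty \cite{GK}. It was applied to matching and noncommutative rank by Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CG}; see also \cite{KS}. Rounding a rank by a cyclic division algebra is due to Ivanyos, Qiao and Subrahmanyam \cite{IQS}. Closely related substitutions are constructed over $\Q$ in \cite{OA3}, and by Hodges and Yin \cite[Section 7]{HY}, who use them in characteristic two. We give a short proof that works for all $p$.

The obstacle in Theorem~\ref{tconj} is that traces see the multiplicities of composition factors only modulo $p$. We use determinants, so that failure to separate gives a multiplicative relation with integer exponents. These can be divided by their greatest common divisor {\em before} taking a logarithmic derivative. The resulting relation among traces is nontrivial modulo $p$, and the substitution detects it. Theorem~\ref{tlr} follows by an input-independent version of the reduction in \cite{DM1} from the left-right action to conjugation.

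Theorem~\ref{tfixed} is reduced to Theorem~\ref{tlr}. Two disjoint orbit closures remain disjoint under one of polynomially many projections to constant dimension, in the spirit of Guo's variety evasive families \cite{Guo}. A quantitative form of Haboush's proof of geometric reductivity \cite{Hab} then takes the place of the Reynolds operator.

For Theorem~\ref{tlower}, we use the fact that a single semistable point can force a divisibility condition on the degrees in $S$; compare \cite{BDP,BI}. For each of exponentially many primes $\ell$, we build a point that forces divisibility by $\ell$. Its support encodes a linear system whose solution has denominator $\ell$, somewhat as in \cite{DO}. The support is tight in Strassen's sense \cite{Str}, and this gives semistability in every characteristic.

\subsection*{Organization of the paper}

Section~\ref{sprelim} gives a criterion for a separating e.s.o.p., and Section~\ref{shit} constructs the substitution. Sections~\ref{sconj}, \ref{slr} and \ref{sfixed} prove Theorems~\ref{tconj}, \ref{tlr} and \ref{tfixed}, each using the one before. Section~\ref{slower} proves Theorem~\ref{tlower} and can be read independently. Section~\ref{sdiscuss} states what remains open.

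\section{Explicit systems of parameters}\label{sprelim}

Each algorithm below needs a field of constants $F\subseteq K$ with an element $q$ of multiplicative order greater than some polynomial bound $Q$. The powers of $q$ also serve as interpolation points. If $p=0$, take $F=\Q$ and $q=2$.

If $p>0$, at most $Q^2$ nonzero elements have order at most $Q$. So any $Q^2+2$ field elements include a suitable $q$. If the given finite field has fewer elements than this, we pass to its smallest extension that has enough. That extension has polynomial cardinality and is found by exhaustive search.

\begin{theorem}[Derksen and Kemper {\cite[Theorem 2.3.12]{DK}}]\label{tDK}
If $G$ is reductive and $S$ is a finite separating set of homogeneous invariants, then $K[V]^G$ is integral over $K[S]$.
\end{theorem}

Weakly skew circuits are polynomially equivalent to algebraic branching programs \cite{MP}. They therefore have polynomial degree. Substituting such circuits into one another, and extracting homogeneous components, can be done in polynomial time.

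\begin{lemma}\label{lcrit}
Suppose one can compute in polynomial time weakly skew circuits for polynomials $P_j(v,\xi)$ that are $G$-invariant in $v$, where $\xi$ is a tuple of boundedly many parameters. Suppose that $v\sim v'$ whenever $P_j(v,\xi)=P_j(v',\xi)$ in $K[\xi]$ for all $j$. Then $K[V]^G$ has a separating e.s.o.p.
\end{lemma}

\proof Evaluate $\xi$ on a grid whose side exceeds the degrees. This gives polynomially many invariants, and they are separating. Their nonconstant homogeneous components are again separating invariants. Now apply Theorem~\ref{tDK}. \qed

\section{Black-box testing for linear matrices}\label{shit}

For $A\in M_m(K)^r$ and an $r$-tuple $B$ of square matrices of a common size, put
\[ L_A(B)=\sum_{i=1}^r A_i\otimes B_i . \]
A subspace $X\subseteq K^m$ is {\em shrunk} by $A$ if $\dim\sum_iA_iX<\dim X$. If $A$ has a shrunk subspace, then $\det L_A(B)=0$ for every $B$. This section proves an explicit converse.

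\begin{theorem}\label{thit}
Let $d>2m^2(r+1)$ be an integer that is nonzero in $K$. One can compute in $\poly(d)$ time an $r$-tuple $T=T[m,r,d]$ of $d\times d$ matrices over $F[\xi,\eta,\zeta]$ such that $\det L_A(T)\ne0$ for every $A\in M_m(K)^r$ without a shrunk subspace.
\end{theorem}

\subsection{A substitution of nearly full rank}

Put
\[ a=d-2m(r+1),\qquad M=md,\qquad J=(r+1)(M+2m),\qquad b=J-d. \]
Then $0<a\le b$ and $a+b=(r+1)M$. Let $q$ have order greater than $J$. Split $\{0,\dots,J-1\}$ into consecutive intervals $I_0,\dots,I_r$ of length $M+2m$. Let $w_j=\prod_{j'\ne j}(q^j-q^{j'})^{-1}$, the product being over $0\le j'<J$. Define Hankel matrices $H_1,\dots,H_r$ by
\[ (H_i)_{l,l'}=\sum_{j\in I_i}w_j\,q^{j(l+l')},\qquad 0\le l,l'<d. \]

\begin{lemma}\label{lhankel}
If $A$ has no shrunk subspace, then $\mathrm{rank}\,L_A(H)\ge ma>(m-1)d$.
\end{lemma}

\proof The second inequality is the assumption on $d$. Suppose the first fails. Then $L_A(H)$ kills a nonzero vector $\sum_{l<a}x_l\otimes e_l$ with $x_l\in K^m$. Put $x(t)=\sum_{l<a}x_lt^l$ and $A_0=0$. Let $y(t)$ be the vector polynomial of degree less than $J$ such that
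\begin{equation}\label{einterp}
y(q^j)=A_i\,x(q^j)\qquad(0\le i\le r,\ j\in I_i).
\end{equation}
The kernel condition reads $\sum_jw_jq^{jl}y(q^j)=0$ for $0\le l<d$. By Lagrange interpolation, $\sum_jw_jf(q^j)$ is the coefficient of $t^{J-1}$ in $f$ whenever $\deg f<J$. If $\deg y\ge b$, then $l=J-1-\deg y$ gives a contradiction. Hence $\deg y<b$.

Let $Z\subseteq K^m\oplus K^m$ be the span of the coefficients of $z(t)=(x(t),y(t))$. Let $X$ be its projection to the first summand, and let $Y=\{y:(0,y)\in Z\}$. Put $k_1=\dim X$, $k_2=\dim Y$, and $k=k_1+k_2=\dim Z\le2m$. Choose coordinates on $Z$ whose first $k_1$ members are pulled back from $X$. The coordinates $z_1(t),\dots,z_k(t)$ of $z(t)$ are linearly independent polynomials. The first $k_1$ have degree less than $a$, and the others have degree less than $b$. Consider
\[ W(t)=\det\bigl(z_u(q^vt)\bigr)_{1\le u\le k,\ 0\le v<k}. \]
Constant row operations make the degrees of the $z_u$ distinct. The top coefficient of $W$ is then a nonzero multiple of a Vandermonde determinant in distinct powers of $q$. So $W\ne0$, and $\deg W<k_1a+k_2b$.

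Define $\pi_i:Z\to K^m$ by $\pi_i(x,y)=y-A_ix$, and let $\rho_i$ be its rank. Since $\pi_i(Z)\supseteq Y$, we have $\rho_i\ge k_2$. Let $j$ be one of the first $M$ elements of $I_i$. By (\ref{einterp}), at $t=q^j$ all columns of the above matrix lie in $\ker\pi_i$. The matrix has corank at least $\rho_i$ there, so $W$ vanishes at $q^j$ to order at least $\rho_i$. Therefore $M\sum_i\rho_i<k_1a+k_2b$. Subtracting $k_2(r+1)M=k_2(a+b)$ gives
\[ 0\ \le\ M\sum_{i=0}^r(\rho_i-k_2)\ <\ a(k_1-k_2)\ \le\ M. \]
It follows that $k_1>k_2$ and that $\pi_i(Z)=Y$ for all $i$. Hence $A_iX=(\pi_0-\pi_i)(Z)\subseteq Y$ for all $i$. So $X$ is shrunk, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thit}}

Read matrix indices modulo $d$. For $0\le u,k<d$, define
\[ (T_i)_{u,u+k}=\eta^k\sum_{l=0}^{d-1}\sum_{j=0}^{d-1}(H_i)_{l,l+k}\ \xi^j\,\zeta^{\,(u-l)j\bmod d}. \]
These matrices are computable in polynomial time. Let $\omega\in K$ be a primitive $d$-th root of unity; it is used only in the analysis. It suffices to show that $L_A(T)$ is nonsingular at $\zeta=\omega$.

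Put $x=\xi\,\mathrm{diag}(\omega^u)$ and $y=\eta\sum_uE_{u,u+1}$. Then $yx=\omega xy$, $x^d=\xi^dI$ and $y^d=\eta^dI$. So the $x^jy^k$ span a finite-dimensional algebra $\mathcal D$ over $K(\xi^d,\eta^d)$. After clearing denominators, a nonzero element of $\mathcal D$ is a $K$-linear combination of the $x^jy^k$ with $j,k\ge0$. Its lexicographically leading coefficient in $(\xi,\eta)$ is an invertible matrix. Thus $\mathcal D$ has no zero divisors, and is a division algebra. We have
\[ T_i(\xi,\eta,\omega)=\sum_{j,k}\Bigl(\sum_l(H_i)_{l,l+k}\,\omega^{-lj}\Bigr)x^jy^k\in\mathcal D,
\qquad T_i(1,1,\omega)=dH_i . \]
By Gaussian elimination over $\mathcal D$, the rank of $L_A(T(\xi,\eta,\omega))$ over $K(\xi,\eta)$ is a multiple of $d$. By Lemma~\ref{lhankel} and specialization, it exceeds $(m-1)d$. So it equals $md$. \qed

\subsection{Recognizable series}

The next lemma is a variant of the hitting theorems in \cite{OA1,OA2,BL,Lu}. We deduce it from Theorem~\ref{thit}.

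\begin{lemma}\label{lseries}
Given $n$ and $r$, one can compute in polynomial time an $r$-tuple $R$ of square matrices over $F[\xi,\eta,\zeta]$ with the following property. Let $C\in M_n(K)^r$ and $u,v\in K^n$. If
\[ \sum_\alpha z^{|\alpha|}\,(u^tC_\alpha v)\,R_\alpha=0 \]
as a power series in $z$, then $u^tC_\alpha v=0$ for every word $\alpha$.
\end{lemma}

\proof Let $(T_0,\dots,T_r)=T[n+1,r+1,d]$, with the least admissible $d$. Put $R_i=\mathrm{adj}(T_0)\,T_i$. Suppose that some $u^tC_\alpha v$ is nonzero. Define maps on $K^n\oplus K$ by
\[ N_0(x,\lambda)=(x+\lambda v,\ u^tx),\qquad N_i(x,\lambda)=(-C_ix,\ 0)\quad(1\le i\le r). \]

We claim that $N=(N_0,\dots,N_r)$ has no shrunk subspace. Suppose $X$ is one. The kernel of $N_0$ lies in the line through $(-v,1)$. So $(-v,1)\in X$, $u^tv=0$, and $N_iX\subseteq N_0X$ for all $i$. The projection $X_0$ of $X$ to $K^n$ contains $v$, and every element of $N_0X$ has the form $(y,u^ty)$ with $y\in X_0$. Hence $C_iX_0\subseteq X_0\cap\ker u^t$ for all $i$. This makes every $u^tC_\alpha v$ zero, and the claim follows.

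By Theorem~\ref{thit}, $L_N(T)$ is invertible over $K(\xi,\eta,\zeta)$. Its last block row is $(u^t\otimes T_0,\ 0)$, so $T_0$ is invertible. Multiplying on the left by $I\otimes T_0^{-1}$, we see that
\[ \begin{pmatrix} I-zL_C(R)& v\otimes I\\ u^t\otimes I&0\end{pmatrix} \]
is invertible at $z=1/\det T_0$. It is therefore invertible for indeterminate $z$. So the Schur complement of its upper left block is nonzero. Up to sign, this complement is the series in the statement. \qed

\section{NNL for the ring of matrix invariants}\label{sconj}

We obtain Theorem~\ref{tconj} from a more precise statement. A tuple $A\in M_m(K)^r$ makes $K^m$ a module over the free algebra on $r$ generators. Composition factors refer to this module.

\begin{theorem}\label{tfactors}
One can compute in $\poly(m,r)$ time a list $\mathcal B[m,r]$ of $r$-tuples of square matrices over $F[\xi,\eta,\zeta,z,s]$ with the following property. If $A,A'\in M_m(K)^r$ satisfy
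\begin{equation}\label{esame}
\det(I-L_A(B))=\det(I-L_{A'}(B))\qquad\mbox{for all }B\in\mathcal B[m,r],
\end{equation}
then $A$ and $A'$ have the same composition factors, with the same multiplicities.
\end{theorem}

\proof Take $R$ from Lemma~\ref{lseries}, with $n=2m^2$. For each $i\le r$ and each matrix position $(a,b)$, the list contains the tuple
\[ B=(zR_1,\ \dots,\ zR_i+sE_{ab},\ \dots,\ zR_r). \]

Assume (\ref{esame}). Let $S^1,\dots,S^h$ be the pairwise non-isomorphic simple tuples that occur in $A$ or $A'$, and let $m_\nu$ be the size of $S^\nu$. Let $n_\nu$ be the multiplicity of $S^\nu$ in $A$ minus its multiplicity in $A'$. Suppose that the $n_\nu$ are not all zero. Let $g$ be their greatest common divisor, and put $e_\nu=n_\nu/g$. Then $\sum_\nu e_\nu m_\nu=0$, and some $e_\nu$ is nonzero in $K$.

Fix $B$ in the list, and put $D_\nu=\det(I-L_{S^\nu}(B))$. This polynomial equals $1$ at $z=s=0$. Putting $A$ and $A'$ in block triangular form turns (\ref{esame}) into
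\[ \Bigl(\prod_\nu D_\nu^{e_\nu}\Bigr)^g=1. \]
A rational function over $K$ whose $g$-th power is $1$ is constant. This is so also when $p$ divides $g$. Hence $\sum_\nu e_\nu\,\partial_sD_\nu/D_\nu=0$. At $s=0$, Jacobi's formula gives
\[ -\frac{\partial_sD_\nu}{D_\nu}
=\tr\Bigl((I-zL_{S^\nu}(R))^{-1}(S^\nu_i\otimes E_{ab})\Bigr)
=\sum_\alpha z^{|\alpha|}\,\tr(S^\nu_\alpha S^\nu_i)\,(R_\alpha)_{ba}. \]
Put $\chi(\alpha)=\sum_\nu e_\nu\tr(S^\nu_\alpha)$. Letting $(a,b)$ vary, we get
\[ \sum_\alpha z^{|\alpha|}\chi(\alpha i)R_\alpha=0\qquad(1\le i\le r). \]

The space $E=\bigoplus_\nu M_{m_\nu}(K)$ has dimension at most $2m^2$. Let $C_j$ be left multiplication by $(S^\nu_j)_\nu$ on $E$. Let $v=(S_i^\nu)_\nu$, and let $u^t$ be the functional $(X_\nu)_\nu\mapsto\sum_\nu e_\nu\tr X_\nu$. Then $\chi(\alpha i)=u^tC_\alpha v$. After padding with zeros, Lemma~\ref{lseries} shows that $\chi$ vanishes on all nonempty words. It vanishes on the empty word because $\sum e_\nu m_\nu=0$.

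By the density theorem, the elements $(S^\nu_\alpha)_\nu$ span $E$. So $u^t=0$. This means that every $e_\nu$ is zero in $K$, a contradiction. \qed

\noindent{\em Proof of Theorem~\ref{tconj}:}
The orbit closure of a tuple contains the direct sum of its composition factors. So (\ref{esame}) implies $A\sim A'$. Apply Lemma~\ref{lcrit} to the polynomials $\det(I-L_A(B))$, $B\in\mathcal B[m,r]$.

For a quiver, let $m$ be the total dimension. Associate with a representation the tuple of $m\times m$ matrices given by the vertex projections and the arrows. The product of general linear groups acts on this tuple by conjugation, so the same determinants are invariants. The invariant subspaces of the tuple are the subrepresentations. Thus (\ref{esame}) implies that the two representations have isomorphic semisimplifications, and so their orbit closures meet. Lemma~\ref{lcrit} applies again. \qed

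\section{NNL for the ring of matrix semi-invariants}\label{slr}

Now let $SL_m(K)\times SL_m(K)$ act on $M_m(K)^r$ from the left and right. We need the First Fundamental Theorem for this action, which holds in every characteristic.

\begin{theorem}[Derksen and Weyman \cite{DW}, Domokos and Zubkov \cite{DZ}]\label{tfft}
The invariant ring is spanned by $1$ and the functions $A\mapsto\det L_A(Y)$, where $Y\in M_e(K)^r$ and $e\ge1$.
\end{theorem}

Let $T$ be an $r$-tuple of $d\times d$ matrices, and let $Z=(Z_{iab})$ be an $rd^2$-tuple of $e\times e$ matrices. Define an $r$-tuple $T*Z$ of $de\times de$ matrices by
\[ (T*Z)_i=T_i\otimes I_e-\sum_{a,b}E_{ab}\otimes Z_{iab}. \]
For fixed $T$, every $r$-tuple of $de\times de$ matrices has this form. If $L_A(T)$ is invertible, put $C_{iab}=L_A(T)^{-1}(A_i\otimes E_{ab})$. Then
\begin{equation}\label{eshift}
\det L_A(T*Z)=(\det L_A(T))^e\,\det(I-L_C(Z)).
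\end{equation}

\noindent{\em Proof of Theorem~\ref{tlr}:}
Let $d_0=2m^2(r+1)+1$. Since $d_0$ is odd, the integers $d_0,d_0+1,d_0+2$ are pairwise coprime. So two of them, say $d_1$ and $d_2$, are nonzero in $K$. For $d\in\{d_1,d_2\}$ and $T=T[m,r,d]$, take the polynomials
\begin{equation}\label{elist}
\det L_A(T)\qquad\mbox{and}\qquad\det L_A(T*B),\quad B\in\mathcal B[md,rd^2].
\end{equation}
Here $T$ and $B$ have disjoint sets of parameters, eight in all. By Lemma~\ref{lcrit}, it suffices to show that $A\sim A'$ if these polynomials agree at $A$ and $A'$.

Suppose $A$ has a shrunk subspace. Then $\det L_{A'}(T)=\det L_A(T)=0$, so $A'$ has one too, by Theorem~\ref{thit}. All determinants in Theorem~\ref{tfft} then vanish at both points, and $A\sim A'$.

Suppose $A$ has no shrunk subspace, and fix $d\in\{d_1,d_2\}$. Specialize the parameters of $T$ in $K$ so that $\det L_A(T)=\det L_{A'}(T)\ne0$. Form the tuples $C$ and $C'$ from $A$ and $A'$ as above. By (\ref{eshift}), (\ref{elist}) and Theorem~\ref{tfactors}, they have the same composition factors. Hence $\det(I-L_C(Z))=\det(I-L_{C'}(Z))$ for all $Z$ of all sizes. By (\ref{eshift}) again, $\det L_A$ and $\det L_{A'}$ agree on all tuples whose size is divisible by $d$.

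Apply this to the direct sum of $d$ copies of an arbitrary tuple $Y$. We get
\[ (\det L_A(Y))^d=(\det L_{A'}(Y))^d\qquad\mbox{for }d=d_1,d_2 . \]
Since $d_1$ and $d_2$ are coprime, $\det L_A(Y)=\det L_{A'}(Y)$. By Theorem~\ref{tfft}, $A\sim A'$. \qed

\section{NNL for the general ring of invariants}\label{sfixed}

To prove Theorem~\ref{tfixed}, we map $V$ equivariantly to a space of matrix tuples so that inequivalent points stay inequivalent. In this section, constants may depend on the root datum, but not on $p$.

Passing to a finite cover of $G$ does not change the invariants, and multiplies $d$ by at most a constant. So we assume that $G$ is the product of a torus and a simply connected semisimple group, and that $\dim G\ge1$. Fix a closed embedding $G\subseteq SL_m$ over $\Z$ in which the maximal torus $T$ is diagonal. Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups.

\subsection{Separating orbits by functions that need not be invariant}

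We use two standard facts from Heintz \cite{Hei}. The first is B\'ezout's inequality, in which the degree of a variety is the sum of the degrees of its components. The second is that a variety of degree at most $\Delta$ is the zero set of polynomials of degree at most $\Delta$. We also use the effective Nullstellensatz.

\begin{theorem}[Koll\'ar \cite{Kol}]\label{tkollar}
Let $\kappa\ge2$ and $\Delta\ge3$. If polynomials $f_i\in K[x_1,\dots,x_\kappa]$ of degree at most $\Delta$ have no common zero, then $1=\sum g_if_i$ with $\deg(g_if_i)\le\Delta^\kappa$.
\end{theorem}

\begin{lemma}\label{lproj}
One can compute in $\poly(n,d)$ time a list $\mu_1,\dots,\mu_r$ of products of linear forms on $V$, of degree $\poly(d)$, with the following property. If $v\not\sim v'$, then some linear combination of the $\mu_j$ is $0$ on $Gv$ and $1$ on $Gv'$.
\end{lemma}

\proof Let $\kappa=2\dim G+1$. Let $X$ and $Y$ be the closures of $Gv$ and $Gv'$. They are disjoint. Let $Z$ be the closure of the image of
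\[ K\times G\times G\to V,\qquad(\lambda,g,g')\mapsto\lambda(gv-g'v'). \]
It is a cone of dimension at most $\kappa$, and it contains $X-Y$. By B\'ezout's inequality, $X$, $Y$, $Z$ and the closures of their linear images have degree at most $\Delta$, for some $\Delta=O((d+1)^\kappa)$ independent of $v$ and $v'$. We take $\Delta\ge3$.

Fix a set $\Lambda\subseteq F$ of size $n\Delta$. For $t\in\Lambda$, put $\ell_t(x)=\sum_{i=1}^nt^{i-1}x_i$. A nonzero vector is killed by at most $n-1$ of these forms. Every intersection of $Z$ with a linear subspace has at most $\Delta$ components. So some $\ell_t$ vanishes identically on none of its components of positive dimension. Choosing such forms in succession, we get $\ell=(\ell_{t_1},\dots,\ell_{t_\kappa})$ with $Z\cap\ker\ell=\{0\}$.

By the graded form of Noether's lemma, $\ell:Z\to K^\kappa$ is finite. For $x\in X$ and $y\in Y$, the sets $X-y$ and $x-Y$ are closed subsets of $Z$. Hence $\ell(X)$ and $\ell(Y)$ are closed. They are disjoint, since each $x-y$ is a nonzero point of $Z$. Apply Theorem~\ref{tkollar} to the union of their equations, and keep the terms that come from $\ell(X)$. This gives a polynomial of degree at most $\Delta^\kappa$ that is $0$ on $\ell(X)$ and $1$ on $\ell(Y)$.

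We may therefore list all monomials of degree at most $\Delta^\kappa$ in $\ell_{t_1},\dots,\ell_{t_\kappa}$, including $1$, for all $(t_1,\dots,t_\kappa)\in\Lambda^\kappa$. Since $\kappa$ is constant, the list has polynomial length. \qed

\subsection{A substitute for the Reynolds operator}

Let $K[G]_{\le D}$ be the space of functions on $G$ given by polynomials of degree at most $D$ in the matrix entries. The group acts on it by left translation.

\begin{lemma}\label{lhaboush}
For each $D\ge1$ there are $G$-modules $E_1,E_2$ of the same dimension $e=\poly(D)$, on which $G$ acts with determinant one, and an equivariant linear map
\[ \phi:K[G]_{\le D}\to E_1\otimes E_2\cong M_e(K) \]
such that $\phi(1)$ is invertible. In suitable bases, the values of $\phi$ on all monomials can be computed in $\poly(D)$ time.
\end{lemma}

\proof Let $\rho$ be the sum of the fundamental weights, taken trivial on the torus factor of $G$. Extend it to characters of $B$ and $B^-$. The big cell $U^-TU$ is the nonvanishing locus of a function $\delta\in\Z[G]$ with $\delta(u^-tu)=\rho(t)$; cf.\ \cite[II.1.9, II.2.6]{Jan}. The projection $x\mapsto u^-(x)$ from the big cell to $U^-$ is defined over $\Z$. So its entries are fixed integral polynomials divided by $\delta^c$, for a constant $c\ge1$. (For $G=SL_m$, the function $\delta$ is the product of the leading principal minors, and $u^-$ comes from Gaussian elimination.)

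Let $h\ge1$ bound $\langle\rho,\alpha^\vee\rangle$ for all roots $\alpha$. If $p=0$ or $p\ge h(cD+1)$, put $N=cD$. Otherwise, let $N+1$ be the least power of $p$ exceeding $cD$. In all cases $cD\le N=O(D^2)$. Define
\begin{align*}
E_1&=\{f\in K[G]: f(gb)=\rho(b)^Nf(g)\mbox{ for }b\in B\},\\
E_2&=\{f\in K[G]: f(gb)=\rho(b)^{-N}f(g)\mbox{ for }b\in B^-\}.
\end{align*}
Both are isomorphic to the induced module $H^0(N\rho)$, of dimension $e=(N+1)^{\dim U}$. This module is irreducible. For $p=0$ this is the Borel--Weil theorem. For $p\ge h(cD+1)$, the weight lies in the closure of the lowest alcove \cite[II.5.6]{Jan}. In the remaining case it is a Steinberg module \cite[II.3.18--3.19]{Jan}. The torus factor acts trivially and the semisimple factor has no nontrivial characters, so $G$ acts with determinant one.

For $f\in K[G]_{\le D}$, let $f_0$ be its component of weight zero under right translation by $T$. The map $f\mapsto f_0$ commutes with left translation. Since $T$ is diagonal, it sends each monomial to itself or to zero. Put
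\[ \gamma(x,y)=y\,u^-(y^{-1}x),\qquad \phi(f)(x,y)=\delta(y^{-1}x)^N f_0(\gamma(x,y)). \]
Since $N\ge cD$, the function $\phi(f)$ is regular on $G\times G$. For $g\in G$, $b\in B$ and $b'\in B^-$, we have
\[ \gamma(gx,gy)=g\gamma(x,y),\qquad\gamma(xb,yb')\in\gamma(x,y)T. \]
The first relation shows that $\phi$ is equivariant. The second shows that $\phi(f)\in E_1\otimes E_2$. The element $\phi(1)$ is nonzero and $G$-fixed. It is thus a nonzero homomorphism $E_2^*\to E_1$ of irreducible modules, and hence invertible.

For the computation, restrict $E_1$ to $U^-$ and $E_2$ to $U$. These restrictions are injective, because $U^-B$ and $UB^-$ are dense in $G$. For a monomial $f$, the restriction of $\phi(f)$ to the affine space $U^-\times U$ is an integral polynomial of degree $O(N)$ in a constant number of variables. It can be expanded in polynomial time. Arrange its coefficients in a matrix, with rows and columns indexed by the monomials on $U^-$ and on $U$. For $f=1$ this matrix has rank $e$. Choose a nonsingular $e\times e$ submatrix. The coefficient functionals of its rows and columns are bases of $E_1^*$ and $E_2^*$. So for every $f$, the submatrix in these positions represents $\phi(f)$. \qed

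\subsection{Proof of Theorem~\ref{tfixed}}

Take $\mu_1,\dots,\mu_r$ from Lemma~\ref{lproj}, and let $D=md\max_j\deg\mu_j$. Since $g^{-1}=\mathrm{adj}(g)$ on $G$, the function $g\mapsto\mu_j(g^{-1}v)$ lies in $K[G]_{\le D}$. Define $\Phi:V\to M_e(K)^r$ by
\[ \Phi_j(v)=\phi\bigl(g\mapsto\mu_j(g^{-1}v)\bigr). \]
This polynomial map is equivariant, and $G$ acts on its target through the left-right action of $SL_e\times SL_e$. So left-right invariants pull back to $G$-invariants.

Suppose $v\not\sim v'$. Choose $\sum c_j\mu_j$ equal to $0$ on $Gv$ and to $1$ on $Gv'$. Then
\[ \sum_jc_j\Phi_j(v)=0,\qquad\sum_jc_j\Phi_j(v')=\phi(1). \]
So the left-right invariant $A\mapsto\det\sum c_jA_j$ separates $\Phi(v)$ from $\Phi(v')$. It follows that the set given by Theorem~\ref{tlr} for $M_e(K)^r$ pulls back to a separating set for $V$.

It remains to find circuits for $\Phi$. Let $R(g)$ be the given representation matrix, viewed as a polynomial map on all of $M_m(K)$. The expression $\mu_j(R(\mathrm{adj}\,g)v)$ has degree at most $D$ in the $m^2$ entries of $g$. By interpolation on a grid of $(D+1)^{m^2}$ points, each of its coefficients is an explicit linear combination of polynomially many products of linear forms in $v$. By Lemma~\ref{lhaboush}, the same is true of each entry of $\Phi_j(v)$. So the pulled-back invariants have weakly skew circuits computable in polynomial time. Now apply Lemma~\ref{lcrit}. \qed

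\section{A lower bound for forms and tensors}\label{slower}

Let $k$, $m$, $V$ and $G$ be as in Theorem~\ref{tlower}. A point is {\em semistable} if some nonconstant homogeneous invariant is nonzero there. Theorem~\ref{tlower} will follow from the next result.

\begin{theorem}\label{tprime}
Let $\ell>k$ be a prime with $2^n<\ell<2^{n+1}$, and suppose that $m\ge7k^2(n+1)$. Then there is a semistable $f\in V$ such that every homogeneous invariant that is nonzero at $f$ has degree divisible by $\ell$.
\end{theorem}

Let $\mathcal E$ be a set of squarefree monomials of degree $k$ in $m$ variables. A function $w:\mathcal E\to\Q$ is {\em balanced} if, for each variable, the weights of the monomials containing it add up to $1$. The set $\mathcal E$ is {\em tight} if the variables can be labelled by pairwise distinct integers so that the labels in each monomial of $\mathcal E$ add up to $0$.

In the case of forms, let $f_{\mathcal E}$ be the sum of the monomials in $\mathcal E$. In the case of tensors, let it be the sum of all $e_{i_1}\otimes\dots\otimes e_{i_k}$ with $x_{i_1}\cdots x_{i_k}\in\mathcal E$.

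\subsection{Geometric invariant theory}

\begin{lemma}\label{lgit}
(a) If $\mathcal E$ is tight and has a nonnegative balanced function, then $f_{\mathcal E}$ is semistable.

\noindent(b) If a homogeneous invariant of degree $D>0$ is nonzero at $f_{\mathcal E}$, then there is a balanced function $w$ such that $(kD/m)\,w$ takes integer values.
\end{lemma}

\proof Let $T$ be the diagonal torus of $G$, and write $f=f_{\mathcal E}$.

(a) Summing the labels against a balanced function shows that the labels of all $m$ variables add up to zero. So the labels, used in each factor of $G$, define a one-parameter subgroup $\tau$ of $T$ that fixes $f$. Since the labels are distinct, the parabolic subgroup of $\tau$ is a Borel subgroup $B=TU$. For $u\in U$, the vector $uf-f$ has only positive $\tau$-weights. Hence every $T$-weight occurring in $f$ also occurs in $uf$.

Suppose $f$ is not semistable. By the Hilbert--Mumford criterion \cite{MFK}, some one-parameter subgroup $\lambda$ drives $f$ to $0$. So does every conjugate of $\lambda$ under its parabolic subgroup $P(\lambda)$. The intersection $P(\lambda)\cap B$ contains a maximal torus, which has the form $u^{-1}Tu$ with $u\in U$. After conjugating in $P(\lambda)$, we may assume that $\lambda$ lies in this torus.

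Then $u\lambda u^{-1}$ lies in $T$ and drives $uf$ to $0$. It therefore pairs positively with every $T$-weight occurring in $f$. But a nonnegative balanced function gives a nontrivial nonnegative combination of these weights that equals zero. (For tensors, give all orderings of a monomial the same coefficient.) This is a contradiction.

(b) The invariant is a linear combination of $T$-invariant monomials of degree $D$ in the coordinates of $V$. One of these is nonzero at $f$. Each of its $D$ factors then corresponds to an element of $\mathcal E$. Let $n_\mu$ be the number of factors corresponding to $\mu\in\mathcal E$. By $T$-invariance, every variable is covered equally often, namely $kD/m$ times. So $w(\mu)=n_\mu m/(kD)$ is balanced. \qed

\subsection{Encoding a linear system by a tight set}

Consider a system of $e$ linear equations
\begin{equation}\label{esystem}
\sum_yM_{I,y}\,y=1\qquad(1\le I\le e),
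\end{equation}
with nonnegative integer coefficients. Put $t_y=\sum_IM_{I,y}$, and assume that $t_y\ge1$ for every unknown $y$.

\begin{lemma}\label{lencode}
Let $m\ge ke+k^2\sum_yt_y$ be a multiple of $k$. There is a tight set $\mathcal E$ in $m$ variables whose balanced functions correspond bijectively to the rational solutions of (\ref{esystem}). Under this correspondence, the value of each unknown is the weight of some monomial. A solution with values in $[0,1]$ gives a nonnegative function.
\end{lemma}

\proof {\em Construction.} For each equation $I$, introduce a group of $k$ variables $x_{I,1},\dots,x_{I,k}$.

For each unknown $y$, write $t=t_y$ and do the following. Choose a cyclic list $(\pi_j)_{j\in\Z/kt}$ in which every $x_{I,h}$ appears exactly $M_{I,y}$ times. For each $j$, introduce new variables $a_j$, $b_j$ and $c_{j,1},\dots,c_{j,k-2}$. Write $c_j=\prod_hc_{j,h}$. Put into $\mathcal E$ the monomials
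\[ P_j=\pi_j\,a_j\,c_j,\qquad Q_j=c_j\,a_{j+1}\,b_j,\qquad R_j=b_j\,b_{j+t}\cdots b_{j+(k-1)t}. \]
Here $R_j$ depends only on $j$ modulo $t$.

This uses $ke+k^2\sum t_y$ variables. Split the remaining ones into groups of $k$, and put the product of each such padding group into $\mathcal E$.

{\em Balanced functions.} The conditions at $c_{j,h}$, $a_{j+1}$ and $b_j$ are, respectively,
\[ w(P_j)+w(Q_j)=1,\qquad w(Q_j)+w(P_{j+1})=1,\qquad w(Q_j)+w(R_j)=1. \]
They say that all the $P_j$ and $R_j$ of one unknown have a common weight $y$, and that all its $Q_j$ have weight $1-y$. The condition at $x_{I,h}$ is then equation $I$. Padding monomials have weight $1$. This proves the assertions on balanced functions.

{\em Tightness.} Consider the rational labellings $\tau$ obtained as follows. On each equation group, each padding group, and the variables of each $R_j$, choose any labels with sum zero. For each unknown, choose $\tau(a_0)$ freely, and put
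\[ \tau(a_{j+1})=\tau(a_j)+\tau(\pi_j)-\tau(b_j). \]
This is consistent around the cycle, because $\sum_j\tau(\pi_j)=\sum_j\tau(b_j)=0$. Finally, choose any labels $\tau(c_{j,h})$ with sum $-\tau(a_j)-\tau(\pi_j)$. Every monomial of $\mathcal E$ then has label sum zero.

These labellings form a vector space, on which each label is a linear function. We check that these functions are pairwise distinct.

The labels in the zero-sum groups are distinct from one another. The label of $a_j$ has coefficient $1$ on the parameter $\tau(a_0)$ of its own unknown. This distinguishes it from the labels in the groups and from the labels of other unknowns. For $j\ne j'$, the part of $\tau(a_j)-\tau(a_{j'})$ that involves the $b$'s is, up to sign, their sum over a nonempty proper cyclic interval. Such an interval is not invariant under rotation by $t$. So it is not a union of index sets of monomials $R_i$, and this part is nonzero.

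If $k=3$, then $\tau(c_{j,1})=-\tau(a_j)-\tau(\pi_j)$. These are the only labels with coefficient $-1$ on this $\tau(a_0)$, and they differ from one another in their $b$-parts. If $k\ge4$, we can raise $\tau(c_{j,h})$ and lower another $\tau(c_{j,h'})$ without changing any other label. This distinguishes $c_{j,h}$ from all other variables.

Choose a rational labelling outside the finitely many hyperplanes on which two labels agree, and clear denominators. \qed

\subsection{Proofs of Theorems~\ref{tprime} and \ref{tlower}}

\noindent{\em Proof of Theorem~\ref{tprime}:}
Write $\ell=\sum_{i=0}^n\epsilon_i2^i$ in binary, so that $\epsilon_n=1$. Put $y_{-1}=0$, and consider the following system in the unknowns $\theta,y_0,\dots,y_{n-1},z_0,\dots,z_n$:
\[ y_{i-1}+\epsilon_i\theta+z_i=1\quad(0\le i\le n),\qquad z_i+2y_i=1\quad(0\le i<n),\qquad 2z_n=1. \]
For $i<n$ it gives $2y_i=y_{i-1}+\epsilon_i\theta$, and hence $y_i=\theta\,2^{-i-1}\sum_{j\le i}\epsilon_j2^j$. The two equations containing $z_n$ then give $\theta\ell/2^n=1/2$. So the system has a unique solution, and in it
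\[ \theta=2^{n-1}/\ell. \]
Since $0\le y_i<\theta<1/2$, all values of this solution lie in $[0,1]$.

There are $2n+2$ equations, and the coefficients add up to at most $6n+4$. We have $k(2n+2)+k^2(6n+4)\le7k^2(n+1)\le m$. So Lemma~\ref{lencode} gives a tight set $\mathcal E$ with exactly one balanced function. That function is nonnegative and takes the value $\theta$.

By Lemma~\ref{lgit}(a), $f_{\mathcal E}$ is semistable. Suppose a homogeneous invariant of degree $D>0$ is nonzero at $f_{\mathcal E}$. By Lemma~\ref{lgit}(b), the number $2^{n-1}kD/(m\ell)$ is an integer. Since $\ell>k\ge3$ is prime, $\ell$ divides $D$. \qed

\noindent{\em Proof of Theorem~\ref{tlower}:}
Every nonconstant homogeneous invariant satisfies a homogeneous monic equation over $K[S]$. So it vanishes wherever all elements of $S$ vanish. Hence some element of $S$ is nonzero at each semistable point.

Put $n=\lfloor m/(7k^2)\rfloor-1$, and let $m$ be so large that $2^n>k$. By Theorem~\ref{tprime}, each prime between $2^n$ and $2^{n+1}$ divides the degree of some element of $S$. By the prime number theorem,
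\[ \sum_{s\in S}\log_2\deg s\ \ge\sum_{\substack{2^n<\ell<2^{n+1}\\ \ell\ \mathrm{prime}}}\log_2\ell\ =\ \Omega(2^n). \]
A circuit of size $\sigma$ with fan-in two computes a polynomial of degree at most $2^\sigma$. This gives the bound on circuit size. A homogeneous system of parameters has at most $\dim V\le m^k$ elements. This gives the bound on its largest degree. \qed

\noindent{\em Remark:} For $p=0$, the doubly exponential growth is the true one. By \cite{Der}, the invariants of degree at most some $\beta=2^{\poly(m)}$ generate these rings. Raise homogeneous generators to the common degree $\mathrm{lcm}(1,\dots,\beta)$ and take generic linear combinations. This gives a homogeneous system of parameters of degree $2^{2^{\poly(m)}}$.

\section{Discussion}\label{sdiscuss}

Three questions are not settled here.

First, the sets in Theorems~\ref{tconj}--\ref{tfixed} have polynomial cardinality, as NNL requires, but the exponents are large. We do not know how to construct in polynomial time a system of exactly $\dim K[V]^G$ parameters given by symbolic determinants.

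Second, the proof of Theorem~\ref{tlower} depends on homogeneity, which is part of the definition of NNL. It does not exclude small circuits for inhomogeneous separating invariants of exponential degree. So the question of \cite{GI} remains open in that form. The theorem also leaves open the complexity of the decision problems of null cone membership and orbit closure intersection.

Third, we do not remove the hardness hypothesis from the results of \cite{M} on the orbit closure of the determinant and on general explicit varieties. Those problems are known to lie in PSPACE \cite{FS2,GSS}. By \cite[Theorem 1.9]{M}, a polynomial-time solution for the determinant would imply strong lower bounds for approximation by symbolic determinants.

\end{document}
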